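\documentclass[11pt]{article}

\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\SH}{\mathscr{H}}
\newcommand{\sq}{\mathsf{Q}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{\bfseries Yau's nodal length estimate for the Anderson Hamiltonian on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
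We prove that, almost surely, the nodal set of the $n$-th eigenfunction of the Anderson Hamiltonian with white noise potential on a closed surface has length comparable to $\sqrt n$. This is the analogue of Yau's conjecture for this operator. An exponential transform leads to a weighted Laplacian whose weight is not Lipschitz, and we obtain the two-sided bound for every weight with Hölder exponent larger than $\frac12$.
\end{abstract}

\section{Introduction}

We study the zeros of the eigenfunctions of the Anderson Hamiltonian
\begin{equation*}\tag{AH}\label{AH}
H=-\Delta+\xi
\end{equation*}
on a smooth closed connected Riemannian surface $M$, where $\xi$ is the white noise on $M$. The potential is a distribution of Hölder regularity just below $-1$, and the operator only exists after the addition of an infinite constant. It was constructed by Allez and Chouk \cite{AC} on the two-dimensional torus, then in \cite{GUZ,Labbe} up to dimension three and in \cite{BDM,Mouzard} on surfaces. Its spectrum is a sequence $\lambda_0<\lambda_1\le\lambda_2\le\dots$ and its eigenfunctions are continuous, so that a real eigenfunction $u$ has a nodal set $\CZ(u)=\{u=0\}$. The closest earlier work on this set is due to Moench \cite{Moench}, who proved unique continuation and Courant's theorem, and described $\CZ(u)$ up to a quasiconformal change of variables. Such a change of variables does not control lengths.

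\medskip

For the Laplacian, Yau \cite{Yau} conjectured that the nodal set of an eigenfunction with eigenvalue $\lambda$ has measure comparable to $\sqrt\lambda$. Donnelly and Fefferman \cite{DF88} proved this for analytic metrics. For smooth metrics, the lower bound is due to Brüning \cite{Bruning} and Yau on surfaces and to Logunov \cite{LogLower} in any dimension. On smooth surfaces, the upper bound $\lambda^{3/4}$ of \cite{Dong,DF90} was improved by a small power by Logunov and Malinnikova \cite{LM}, and \cite{LogUpper} gives a polynomial bound in any dimension. These upper bounds rely on monotonicity formulas or Carleman estimates in which the coefficients are differentiated, and they do not apply to \eqref{AH}. For equations with Hölder coefficients, see \cite{HJ} for volume estimates under an assumption on the growth of the solution.

\medskip

In this work, we obtain the sharp order of the nodal length for \eqref{AH}. We show that there is almost surely a finite constant $C$ such that
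\begin{equation*}
C^{-1}\sqrt{\lambda-\lambda_0}\le\SH^1\big(\CZ(u)\big)\le C\sqrt{\lambda-\lambda_0}
\end{equation*}
for every real eigenfunction $u$ with eigenvalue $\lambda$, where $\SH^1$ is the one-dimensional Hausdorff measure. We know of no earlier upper bound in terms of $\lambda$ for this operator. The first step is the exponential transform of Hairer and Labbé \cite{HL}, applied to the quadratic form as in \cite{GUZ,MvZ,MO}. The ground state is of the form $e^X$ with $X\in\CC^\alpha$ for every $\alpha<1$, and $v=e^{-X}u$ solves
\begin{equation*}
-\nabla\cdot\big(e^{2X}\nabla v\big)=(\lambda-\lambda_0)e^{2X}v.
\end{equation*}
The rest of the argument is deterministic and applies to any $X\in\CC^\alpha$ with $\alpha>\frac12$. It includes the case $X=0$, which is Yau's conjecture on smooth surfaces. We use no earlier bound for that case and make no claim of priority for it. What white noise requires, and what a theorem for smooth coefficients does not give, is a constant that depends on $X$ only through a norm weaker than the Lipschitz norm.

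\medskip

Since the work of Nazarov, Polterovich and Sodin \cite{NPS} and Roy-Fortin \cite{RF}, it is known that the nodal length on a smooth surface is governed by the mean growth rate of the eigenfunction on squares of side $k^{-1}$, where $k\simeq\sqrt\lambda$. To bound this mean, we follow the function $\log|v|$ through the scales. When its slope is much larger than $k$, a Carleman estimate shows that it is asymptotically subharmonic, even after the subtraction of an arbitrary linear function. The rough weight is handled there by a second exponential transform, in which $X$ is mollified at the scale given by the large parameter, as in Brown's work on the Calderón problem \cite{Brown}. A subharmonic function is almost affine on most small squares, hence the slope has a bounded mean total variation as long as it stays large. This alone would lose a factor $\log k$, because the slope can become small and then large again at each scale. We remove the loss by showing that wherever the slope becomes large, it stays large down to the scale $k^{-1}$ on a fixed proportion of the nearby points.

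\medskip

Section \ref{SecSub} collects the facts that we need about subharmonic functions. Section \ref{SecRenorm} recalls the construction of $H$ and reduces the problem to a weighted equation, for which Section \ref{SecCarleman} proves the Carleman estimate. We bound the mean growth rate in Section \ref{SecGrowth} and the nodal length in a square of side $k^{-1}$ in Section \ref{SecCell}. The main results, Theorems \ref{ThmWeighted} and \ref{ThmAnderson}, are stated and proved in Section \ref{SecSurface}.

\section{Subharmonic functions}\label{SecSub}

All functions are real-valued. Squares are half-open with sides parallel to the axes. We write $\overline Q$ and $Q^\circ$ for the closure and the interior of $Q$, and $jQ$ for the concentric square that is $j$ times larger. The unit square centered at the origin is denoted by $\sq$. The constant $-\infty$ counts as a subharmonic function. The first lemma is the usual extraction of a rate function in the theory of large deviations.

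\begin{lemma}\label{LemProfile}
Let $\Omega\subset\R^2$ be open, $(g_n)$ bounded in $L^2(\Omega)$ and $S_n\to\infty$. Along a subsequence, there exists an upper semicontinuous function $s:\Omega\to[-\infty,0]$ such that
\begin{align*}
\liminf_{n\to\infty}\frac1{S_n}\log\|e^{-S_n\varphi}g_n\|_{L^2(O)}&\ge\sup_O(s-\varphi),\\
\limsup_{n\to\infty}\frac1{S_n}\log\|e^{-S_n\varphi}g_n\|_{L^2(E)}&\le\max_E(s-\varphi)
\end{align*}
for every continuous function $\varphi$, open set $O\subset\Omega$ and compact set $E\subset\Omega$.
\end{lemma}

\begin{proof}
Extract a subsequence such that $I(B)=\lim S_n^{-1}\log\|g_n\|_{L^2(B)}$ exists in $[-\infty,0]$ for every open disc $B\subset\Omega$ with rational center and radius. The function $s(y)=\inf_{B\ni y}I(B)$ is upper semicontinuous. For the first bound, restrict the norm to small discs containing a given point of $O$. For the second one, let $a>\max_E(s-\varphi)$ and cover $E$ by finitely many discs such that $I(B)-\inf_B\varphi<a$.
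\end{proof}

We call $s$ a \emph{profile} of the sequence. It is determined by the subsequence, since the two bounds give
\begin{equation}\label{EqProfile}
s(y)=\lim_{\rho\to0}\limsup_{n\to\infty}\frac1{S_n}\log\|g_n\|_{L^2(B(y,\rho))}.
\end{equation}
Our Carleman estimate fails for one value of the gradient of the weight. The next lemma says that one value can be ignored. Arguments of this kind are standard for viscosity solutions, see \cite{IS,JLM}.

\begin{lemma}\label{LemTest}
Let $s:\Omega\to[-\infty,\infty)$ be upper semicontinuous and not subharmonic, and let $b\in\R^2$. There exist $y_0\in\Omega$ and a quadratic polynomial $\varphi$ with $\Delta\varphi<0$ and $\nabla\varphi(y_0)\ne b$ such that $s-\varphi$ has a finite strict local maximum at $y_0$.
\end{lemma}

\begin{proof}
Subtracting $b\cdot y$ from $s$, we can assume that $b=0$. There exist a closed disc and a harmonic polynomial $h$ such that $s\le h$ on its boundary but not everywhere inside. For small $\kappa>0$, the function $s-h+\kappa|y|^2$ has a finite maximum at an interior point $y_0$. Let $\varphi$ be the second order Taylor polynomial of $h-\kappa|y|^2$ at $y_0$, plus $\kappa'|y-y_0|^2$, where $\kappa'\in(0,\kappa)$ is such that the Hessian $\varphi''$ is invertible. Then $\Delta\varphi<0$ and $s-\varphi$ has a strict local maximum at $y_0$. We are done unless $\nabla\varphi(y_0)=0$.

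In that case we can assume that $y_0=0$ and that $\varphi$ is a quadratic form. Fix a closed disc around $0$ on which the maximum is strict, and choose $z$ close to $0$ with $\varphi(z)<0$. The maximum of $s-\varphi(\cdot-z)$ over this disc is attained at an interior point $y_1$. We have $y_1\ne z$ since
\begin{equation*}
s(z)\le s(0)+\varphi(z)<s(0)-\varphi(-z).
\end{equation*}
Hence $\nabla\varphi(y_1-z)\ne0$, and it remains to add a small positive multiple of $|y-y_1|^2$ to $\varphi(\cdot-z)$.
\end{proof}

For a square $R$ of side $\theta$ with $\overline{3R}\subset\Omega$ and $b\in\R^2$, set
\begin{equation*}
d_s(R,b)=\frac1\theta\Big(\max_{y\in\overline{3R}}\big(s(y)-b\cdot y\big)-\sup_{y\in R^\circ}\big(s(y)-b\cdot y\big)\Big).
\end{equation*}

\begin{lemma}\label{LemFlat}
Let $\Omega$ be open and connected, $E\subset\Omega$ a closed square with integer side and $a>0$. Let $s\le0$ be subharmonic in $\Omega$ with $\max_Es\ge-a$. Divide $E$ into squares $R$ of side $\theta$, where $\theta^{-1}$ is an integer that is large in terms of $\Omega$ and $E$. There exist vectors $b_R$ with $|b_R|\le C\theta^{-1}$ and
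\begin{equation*}
\sum_R|R|\,d_s(R,b_R)+\sum_R\int_R|\nabla s-b_R|\dd y\le C\theta|\log\theta|,
\end{equation*}
where $C$ only depends on $\Omega,E$ and $a$.
\end{lemma}

\begin{proof}
These functions $s$ form a bounded subset of $L^1_{\mathrm{loc}}(\Omega)$, see \cite[Theorem 4.1.9]{Hormander}. On a fixed neighborhood of $E$, the Riesz decomposition thus gives
\begin{equation*}
s(y)=h(y)+\int\log|y-z|\dd\mu(z)
\end{equation*}
with $\|h\|_{\CC^2}\le C$ and $\mu$ a positive measure of mass at most $C$. Denote by $y_R$ the center of $R$ and set
\begin{equation*}
b_R=\nabla h(y_R)+\int_{|z-y_R|>5\theta}\frac{y_R-z}{|y_R-z|^2}\dd\mu(z).
\end{equation*}
We bound the supremum over $R^\circ$ from below by the mean over $R$. If $|z-y_R|\le5\theta$, the maximum of $\log|\cdot-z|$ over $\overline{3R}$ exceeds its mean over $R$ by at most a constant. For the other points $z$ and for $h$, we use Taylor's formula. This gives
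\begin{equation*}
\theta\,d_s(R,b_R)+\frac1\theta\int_R|\nabla s-b_R|\dd y\le C\theta^2+C\int\frac{\theta^2}{\theta^2+|z-y_R|^2}\dd\mu(z).
\end{equation*}
The sum of the right-hand side over $R$ is at most $C|\log\theta|$, and we multiply by $\theta$.
\end{proof}

\section{Renormalization and ground state}\label{SecRenorm}

Let $\xi_\eps=e^{\eps\Delta}\xi$ and let $\overline\xi$ be the mean of $\xi$ over $M$. Denote by $Y_\eps$ the solution with zero mean of
\begin{equation*}
\Delta Y_\eps=\xi_\eps-\overline\xi
\end{equation*}
and set $c_\eps=\frac1{4\pi}|\log\eps|$. The following statement is the only probabilistic input of the paper. It is a form of the usual enhancement of the noise, see \cite{BDM,HL,Mouzard}, and we recall the argument.

\begin{proposition}\label{PropNoise}
For every $\kappa\in(0,1)$, the pair $(Y_\eps,|\nabla Y_\eps|^2-c_\eps)$ converges in probability in $\CC^{1-\kappa}(M)\times\CC^{-\kappa}(M)$ to a limit $(Y,W)$.
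\end{proposition}

\begin{proof}
Let $\mathsf p_t$ be the heat kernel and $d$ the distance on $M$. The covariance of $\nabla Y_\eps(x)$ and $\nabla Y_{\eps'}(y)$ is $\Gamma_{\eps+\eps'}(x,y)$, where
\begin{equation*}
\Gamma_\eps(x,y)=\int_\eps^\infty(t-\eps)\nabla_x\nabla_y\mathsf p_t(x,y)\dd t.
\end{equation*}
We have $|\nabla_x\nabla_y\mathsf p_t|\le Ct^{-2}e^{-cd^2/t}$ for $t\le1$, with exponential decay for large $t$. Hence $|\Gamma_\eps|\le C(1+|\log d|)$ and $|\Gamma_\eps-\Gamma_0|\le C\eps^ad^{-2a}$ for any small $a>0$. Let $W_\eps=|\nabla Y_\eps|^2-\E|\nabla Y_\eps|^2$. By Wick's formula, the covariance of $W_\eps$ and $W_{\eps'}$ is $2|\Gamma_{\eps+\eps'}|^2$. For $\eps'\le\eps$ and $t\le1$, this gives the first of the bounds
\begin{equation*}
\E\big|e^{t\Delta}(W_\eps-W_{\eps'})(x)\big|^2\le C\eps^at^{-2a},\qquad\E\big|e^{t\Delta}(\xi_\eps-\xi_{\eps'})(x)\big|^2\le C\eps^at^{-1-a},
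\end{equation*}
and the second one follows from $\mathsf p_t(x,x)\le Ct^{-1}$ and the spectral theorem. By Gaussian hypercontractivity and the Besov embeddings, $W_\eps$ converges in $\CC^{-\kappa}$ and $\xi_\eps$ in $\CC^{-1-\kappa}$. The Schauder estimates give the convergence of $Y_\eps$. Finally, the trace of $\nabla_x\nabla_y\mathsf p_t$ on the diagonal is $\frac1{4\pi t^2}+O(t^{-1})$, so $\E|\nabla Y_\eps|^2-c_\eps$ converges uniformly on $M$.
\end{proof}

Fix $\kappa<\frac12$. For $u=e^{Y_\eps}w$, an integration by parts gives
\begin{equation*}
\int_M|\nabla u|^2+(\xi_\eps+c_\eps)u^2=\int_Me^{2Y_\eps}|\nabla w|^2+V_\eps w^2,\qquad V_\eps=e^{2Y_\eps}\big(\overline\xi+c_\eps-|\nabla Y_\eps|^2\big).
\end{equation*}
The product is continuous from $\CC^{1-\kappa}\times\CC^{-\kappa}$ to $\CC^{-\kappa}$, hence $V_\eps$ converges to $V=e^{2Y}(\overline\xi-W)$. Write $V=\overline V+\nabla\cdot U$, where $\overline V$ is the mean of $V$ and $U=\nabla\Delta^{-1}(V-\overline V)\in\CC^{1-\kappa}$. The limit form is
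\begin{equation}\label{EqForm}
\mathfrak a(w,\phi)=\int_Me^{2Y}\nabla w\cdot\nabla\phi-U\cdot\nabla(w\phi)+\overline Vw\phi,\qquad w,\phi\in H^1(M).
\end{equation}
The Anderson Hamiltonian $H$ is the self-adjoint operator on $L^2(M)$ with form domain $e^YH^1(M)$ and form $\mathfrak a(e^{-Y}\cdot,e^{-Y}\cdot)$. It has a compact resolvent. The coefficients in \eqref{EqForm} are uniform limits of their regularized versions, so $H$ is the limit in probability of $-\Delta+\xi_\eps+c_\eps$ in the norm resolvent sense.

\begin{proposition}\label{PropGround}
Almost surely, $H$ has a ground state $e^X$ with $X\in\CC^\alpha(M)$ for every $\alpha<1$. A function $u$ satisfies $Hu=\lambda u$ if and only if $v=e^{-X}u$ belongs to $H^1(M)$ and is a weak solution of
\begin{equation*}
-\nabla\cdot(e^{2X}\nabla v)=(\lambda-\lambda_0)e^{2X}v.
\end{equation*}
\end{proposition}

\begin{proof}
Let $w_0$ minimize $\mathfrak a(w,w)$ under the constraint $\int e^{2Y}w^2=1$. Replacing it by $|w_0|$, we can assume that $w_0\ge0$. It solves a uniformly elliptic equation in divergence form with Hölder coefficients. It is therefore of class $\CC^1$, and it is positive by the Harnack inequality, see \cite[Chapter 8]{GT}. Set $X=Y+\log w_0$. Multiplication by $w_0$ is an automorphism of $H^1(M)$, and for $v,\phi\in H^1(M)$ we have
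\begin{equation*}
\mathfrak a(w_0v,w_0\phi)=\int_Me^{2X}\nabla v\cdot\nabla\phi+\mathfrak a(w_0,w_0v\phi)=\int_Me^{2X}\nabla v\cdot\nabla\phi+\lambda_0\int_Me^{2X}v\phi.\qedhere
\end{equation*}
\end{proof}

\section{The weighted equation}\label{SecCarleman}

In this section and the next two, we work in the square $\CU=(-5,5)^2$. Fix $\alpha\in(\frac12,1)$ and $\Lambda\ge1$. A \emph{solution} with frequency $k\ge1$ is a nonzero function $v\in H^1(\CU)$ such that
\begin{equation}\label{EqLocal}
\nabla\cdot(e^{2X}\nabla v)+k^2q\,e^{2X}v=0,\qquad\|X\|_{\CC^\alpha(\CU)}+\|q\|_{W^{1,\infty}(\CU)}\le\Lambda.
\end{equation}
Solutions are locally of class $\CC^{1,\alpha}$. Constants may depend on $\alpha$ and $\Lambda$, but never on $v,k,X$ or $q$.

\medskip

Consider solutions $v_n$ with frequencies $k_n$ and with coefficients that may depend on $n$. Let $\Omega$ be a bounded open set, and let $x_n\in\CU$ and $r_n\in(0,1]$ be such that $x_n+r_n\Omega\subset\CU$. Let $p_n\in\R^2$ and $\gamma_n>0$ satisfy
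\begin{equation}\label{EqRegime}
r_n\gamma_n\to\infty,\qquad\frac{|p_n|+\gamma_n}{k_n}\to\infty,\qquad\gamma_n\ge r_n|p_n|.
\end{equation}
We drop the index $n$, regard $v,X$ and $q$ as functions of $y=(x-x_n)/r_n\in\Omega$, and set
\begin{equation*}
K=rk,\qquad P=rp,\qquad S=r\gamma,\qquad\tau=|P|+S.
\end{equation*}
In these variables, the equation holds with $K$ in place of $k$ and we have
\begin{equation}\label{EqScaled}
S\to\infty,\qquad\frac K\tau\to0,\qquad r\tau\le2S,\qquad[X]_{\CC^\alpha}\le\Lambda r^\alpha,\qquad|\nabla q|\le\Lambda r.
\end{equation}
Note that $\tau$ can be much larger than $e^S$, so no power of $\tau$ may be lost below. We write $\|\cdot\|$ for the norm of $L^2$ and $\|f\|_\tau=\tau\|f\|+\|\nabla f\|$. The following estimate is obtained by the classical commutator method.

\begin{lemma}\label{LemCarleman}
Let $\varphi$ be a quadratic polynomial with $\Delta\varphi<0$ and set $\psi=P\cdot y+S\varphi$. Let $B$ be an open disc with $\overline B\subset\Omega$ on which $|\nabla\psi|\ge c\tau$, with $c>0$ independent of $n$, and let $E\subset B$ be compact. Set $\CL=e^{-\psi}(\Delta+K^2q)e^\psi$. For $n$ large, all $f\in H^1$ and $F,G\in L^2$ supported in $E$ with $\CL f=F+\nabla\cdot G$ satisfy
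\begin{equation*}
\sqrt S\,\|f\|_\tau\le C\big(\|F\|+\tau\|G\|\big),
\end{equation*}
with $C$ independent of $n$.
\end{lemma}

\begin{proof}
Assume first that $f\in H^2$ has compact support in $B$. Write $\CL=\CL_++\CL_-$ with
\begin{equation*}
\CL_+=\Delta+|\nabla\psi|^2+K^2q,\qquad\CL_-=2\nabla\psi\cdot\nabla+\Delta\psi,
\end{equation*}
and set $\mathcal E=\|\CL_+f\|^2+\|\CL_-f\|^2+S\tau^2\|f\|^2$ and $\nu=\nabla\psi/|\nabla\psi|$. We have
\begin{equation*}
\|\nabla f\|^2\le\|\CL_+f\|\|f\|+C\tau^2\|f\|^2,\qquad\tau\|\nu\cdot\nabla f\|\le C\|\CL_-f\|+CS\|f\|.
\end{equation*}
Since $1\le S\le\tau$, this gives
\begin{equation}\label{EqEnergy}
\|f\|_\tau\le C\sqrt{\mathcal E/S},\qquad\|\nu\cdot\nabla f\|\le C\tau^{-1}\sqrt{\mathcal E}.
\end{equation}
As $\Delta\psi$ is constant, integration by parts yields
\begin{equation*}
\langle\CL_+f,\CL_-f\rangle=-2S\int\Big(\varphi''(\nabla f,\nabla f)+\varphi''(\nabla\psi,\nabla\psi)f^2\Big)-K^2\int(\nabla q\cdot\nabla\psi)f^2,
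\end{equation*}
and the last term is $O(SK^2\|f\|^2)$ by \eqref{EqScaled}. Let $\omega=-\varphi''(\nu^\perp,\nu^\perp)$, so that $|\omega|+|\nabla\omega|\le C$. Because $(\nu,\nu^\perp)$ is an orthonormal basis of the plane, we have
\begin{equation*}
-\varphi''(\nabla\psi,\nabla\psi)=\big(|\Delta\varphi|-\omega\big)|\nabla\psi|^2,\qquad-\varphi''(\nabla f,\nabla f)\ge\omega|\nabla f|^2-C|\nu\cdot\nabla f||\nabla f|.
\end{equation*}
Moreover
\begin{equation*}
\int\omega\big(|\nabla f|^2-|\nabla\psi|^2f^2\big)=\int\big(\omega K^2qf^2-\omega f\CL_+f-f\nabla\omega\cdot\nabla f\big).
\end{equation*}
It follows that $\langle\CL_+f,\CL_-f\rangle\ge2c^2|\Delta\varphi|S\tau^2\|f\|^2-C\mathcal R$ with
\begin{equation*}
\mathcal R=S\Big(K^2\|f\|^2+\|f\|\|\CL_+f\|+\|f\|\|\nabla f\|+\|\nu\cdot\nabla f\|\|\nabla f\|\Big).
\end{equation*}
By \eqref{EqEnergy}, $\mathcal R\le C(K^2\tau^{-2}+\sqrt S\tau^{-1})\mathcal E=o(1)\mathcal E$. Thus $\mathcal E\le C\|\CL f\|^2$ for $n$ large, and
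\begin{equation}\label{EqCarlemanL2}
\sqrt S\,\|f\|_\tau\le C\|\CL f\|.
\end{equation}

For the general case, let $z=(\Delta-\tau^2)^{-1}\nabla\cdot G$ on $\R^2$, so that $\|z\|_\tau\le2\|G\|$. Fix $\zeta\in\CC_c^\infty(B)$ equal to $1$ near $E$. Then $\CL(\zeta z)-\nabla\cdot G$ belongs to $L^2$, with norm at most $C\tau\|z\|_\tau$. Hence $f-\zeta z\in H^2$ and $\|\CL(f-\zeta z)\|\le\|F\|+C\tau\|G\|$. We apply \eqref{EqCarlemanL2} to $f-\zeta z$ and use $\sqrt S\|\zeta z\|_\tau\le C\tau\|G\|$.
\end{proof}

\begin{proposition}\label{PropSub}
Assume \eqref{EqRegime} and let $a_n>0$ be such that the functions
\begin{equation*}
g_n(y)=a_ne^{-r_np_n\cdot y}v_n(x_n+r_ny)
\end{equation*}
are bounded in $L^2(\Omega)$. Then every profile of $(g_n)$ with $S_n=r_n\gamma_n$ is subharmonic in $\Omega$.
\end{proposition}

\begin{proof}
Suppose that a profile $s$ is not subharmonic. Along a subsequence, either $|P|/S\to\infty$ or $P/S$ has a finite limit $-b$. In the first case, we set $b=0$. Let $y_0$ and $\varphi$ be given by Lemma \ref{LemTest} and let $\psi=P\cdot y+S\varphi$. Denote by $B_\rho$ the disc of radius $\rho$ around $y_0$. In both cases, we can fix $\rho>0$ such that $|\nabla\psi|\ge c\tau$ on $B_{2\rho}$ for $n$ large and
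\begin{equation}\label{EqStrict}
(s-\varphi)(y_0)>\max_{\mathcal A}(s-\varphi),\qquad\mathcal A=\overline{B_{2\rho}}\setminus B_\rho.
\end{equation}

Let $X_\tau$ be a mollification of $X$ at scale $\tau^{-1}$ and set $\delta=(r/\tau)^\alpha$. On $B_{2\rho}$, we have $|X-X_\tau|\le C\delta$ and $|\nabla X_\tau|\le C\delta\tau$. Since $\alpha>\frac12$ and $r\le1$, \eqref{EqScaled} gives
\begin{equation}\label{EqHalf}
\delta\tau=r^\alpha\tau^{1-\alpha}\le(r\tau)^{1-\alpha}\le(2S)^{1-\alpha}=o(\sqrt S).
\end{equation}
With $\varrho=e^{2(X-X_\tau)}=1+O(\delta)$, the new unknown $w=e^{X_\tau}v$ solves
\begin{equation*}
\nabla\cdot\big(\varrho(\nabla w-w\nabla X_\tau)\big)+\varrho\nabla X_\tau\cdot(\nabla w-w\nabla X_\tau)+K^2q\varrho w=0.
\end{equation*}
Therefore $(\Delta+K^2q)w=F_0+\nabla\cdot G_0$ with
\begin{equation*}
|F_0|+\tau|G_0|\le C\delta\tau\big(|\nabla w|+\tau|w|\big).
\end{equation*}
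Let $\chi\in\CC_c^\infty(B_{5\rho/3})$ take values in $[0,1]$ and be equal to $1$ on $B_{4\rho/3}$. Set $\widetilde w=e^{-\psi}w$ and $f=\chi\widetilde w$. Then $\CL f=F+\nabla\cdot G$ with
\begin{equation*}
G=\chi e^{-\psi}G_0,\qquad F=\chi e^{-\psi}(F_0+\nabla\psi\cdot G_0)-e^{-\psi}\nabla\chi\cdot G_0+[\CL,\chi]\widetilde w.
\end{equation*}
If $\mathcal A'$ denotes the support of $\nabla\chi$, we get
\begin{equation*}
\|F\|+\tau\|G\|\le C\delta\tau\|f\|_\tau+C\big\|e^{-\psi}\big(|\nabla v|+\tau|v|\big)\big\|_{L^2(\mathcal A')}.
\end{equation*}
Testing the equation of $v$ against $\zeta^2e^{-2\psi}v$, with a cut-off $\zeta$ supported in $\mathcal A$ and equal to $1$ on $\mathcal A'$, shows that the last term is at most $C\tau\|e^{-\psi}v\|_{L^2(\mathcal A)}$. We now apply Lemma \ref{LemCarleman} and absorb the first term with \eqref{EqHalf}. After division by $\tau$, this gives
\begin{equation*}
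\sqrt S\,\|e^{-\psi}v\|_{L^2(B_\rho)}\le C\|e^{-\psi}v\|_{L^2(\mathcal A)}.
\end{equation*}
As $e^{-\psi}v$ is a constant multiple of $e^{-S\varphi}g_n$, Lemma \ref{LemProfile} yields $\sup_{B_\rho}(s-\varphi)\le\max_{\mathcal A}(s-\varphi)$. This contradicts \eqref{EqStrict}.
\end{proof}

In particular, a solution does not vanish on any nonempty open subset of $\CU$. Indeed, take $g_n=v$, $x_n=p_n=0$, $r_n=1$ and $\gamma_n=n$. The profile equals $0$ on the support of $v$ and $-\infty$ outside, so the support is $\CU$.

\section{Growth on squares}\label{SecGrowth}

Let $v$ be a solution with frequency $k$. The squares $Q$ considered from now on are contained in $[-1,1]^2$ and have side $r\le1$. For $p\in\R^2$, we define the growth rates
\begin{equation*}
D(Q,p)=\frac1r\log\frac{\|e^{-p\cdot x}v\|_{L^2(3Q)}}{\|e^{-p\cdot x}v\|_{L^2(Q)}},\qquad D(Q)=D(Q,0).
\end{equation*}
They are finite and nonnegative. Comparing the weight with its value at the center of $Q$, we see that
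\begin{equation}\label{EqTilt}
D(Q)\le D(Q,p)+3|p|.
\end{equation}
In the setting of Proposition \ref{PropSub} with $\Omega$ connected and $s\not\equiv-\infty$, Lemma \ref{LemProfile} gives
\begin{equation}\label{EqTransfer}
\limsup_{n\to\infty}\frac1{\gamma_n}D\big(x_n+r_nR,\,p_n+\gamma_nb\big)\le d_s(R,b)
\end{equation}
for every $b\in\R^2$ and every square $R$ with $\overline{3R}\subset\Omega$.

\medskip

Apply Lemma \ref{LemFlat} with $\Omega=(3\sq)^\circ$, $E=\overline\sq$ and $a=1$. We fix an integer $m\ge10$ so large that its bound is at most $\frac14$ for $\theta=1/m$, and $A\ge1$ such that $|b_R|\le A$. The \emph{children} of a square are the $m^2$ equal squares into which it is divided. Descendants and generations refer to the iteration of this division.

\begin{lemma}\label{LemStep}
There exists $T\ge1$ such that the following holds for every solution, every square $Q$ of side $r$ and every $p\in\R^2$.
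\begin{itemize}
\item[(i)] If $\gamma\ge\max\big(D(Q,p),T/r,r|p|\big)$ and $|p|+\gamma\ge Tk$, one can assign to the children $R$ of $Q$ vectors $p_R$ such that
\begin{equation*}
|p_R-p|\le A\gamma,\qquad\frac1{m^2}\sum_RD(R,p_R)\le\frac\gamma2.
\end{equation*}
\item[(ii)] If $|p|\ge T(k+1/r)$, then $D(Q)+D(Q,p)\ge|p|/T$.
\end{itemize}
\end{lemma}

\begin{proof}
Both statements get weaker as $T$ grows, so we treat them separately. Suppose that (i) has a counterexample for each $T=n$. This sequence satisfies \eqref{EqRegime}. Let $x_n$ be the center of the square and normalize $g_n$ in $L^2(3\sq)$. Then $\|g_n\|_{L^2(\sq)}\ge e^{-S_n}$, so Proposition \ref{PropSub} gives a subharmonic profile $s\le0$ with $\max_{\overline\sq}s\ge-1$. By Lemma \ref{LemFlat} and \eqref{EqTransfer}, the vectors $p_n+\gamma_nb_R$ have the required properties for $n$ large, which is a contradiction.

Suppose now that (ii) has a counterexample for each $T=n$, with vectors $p_n$. We apply Proposition \ref{PropSub} with $\gamma_n=|p_n|$ and with the vector $0$ in the exponential, again normalizing $g_n$ in $L^2(3\sq)$. Since $D(Q_n)=o(\gamma_n)$, the profile attains its maximum $0$ on $\overline\sq$, and $s\equiv0$ by the maximum principle. We can assume that $p_n/|p_n|$ converges to a unit vector $b$. Lemma \ref{LemProfile} then gives
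\begin{equation*}
\liminf_{n\to\infty}\frac{D(Q_n,p_n)}{|p_n|}\ge\sup_{3\sq}(-b\cdot y)-\sup_\sq(-b\cdot y)\ge1,
\end{equation*}
which is again a contradiction.
\end{proof}

Set $C_0=m^2+3A$. Taking $p=0$ and $\gamma=t$ in (i) and using \eqref{EqTilt}, we get
\begin{equation}\label{EqJump}
t\ge\max\big(D(Q),T/r,Tk\big)\quad\Longrightarrow\quad D(R)\le C_0t\ \text{ for every child $R$ of $Q$}.
\end{equation}
The next lemma finds, near a square with large growth, a smaller square on which the growth is almost entirely due to one exponential.

\begin{lemma}\label{LemSlope}
For every $\beta>0$, there exists an integer $J\ge1$ with the following property. Let $Q$ be a square of side $r$, divide $5Q$ into $25$ squares $Q'$ of side $r$, and let $t\ge J(k+1/r)$. Assume that $D(Q)\ge t$ and that $D(Q')\le C_0t$ for all $Q'$. Then there exist a descendant $R$ of some $Q'$, at most $J$ generations below it, and $p\in\R^2$ such that
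\begin{equation*}
|p|\ge t/J,\qquad D(R,p)\le\beta|p|.
\end{equation*}
\end{lemma}

\begin{proof}
Take a counterexample for each $J=n$. Going from $Q$ to each $Q'$ through neighboring squares, we obtain $\|v\|_{L^2(7Q)}\le5e^{3C_0tr}\|v\|_{L^2(Q)}$. Apply Proposition \ref{PropSub} on $(7\sq)^\circ$ with $p_n=0$, $\gamma_n=t_n$ and $g_n$ normalized in $L^2(7\sq)$. The profile satisfies
\begin{equation*}
\max_{\overline\sq}s\ge-3C_0,\qquad\max_{\overline{3\sq}}s\ge1+\sup_{\sq^\circ}s.
\end{equation*}
It is thus a subharmonic function that is not constant in $(5\sq)^\circ$, hence $\int_{5\sq}|\nabla s|>0$. Use Lemma \ref{LemFlat} with $E=\overline{5\sq}$ and $\theta=m^{-j}$. As $j\to\infty$, the sum $\sum|R||b_R|$ converges to this integral while $\sum|R|d_s(R,b_R)$ converges to $0$. So $d_s(R,b_R)<\beta|b_R|$ for some $j$ and some $R$. By \eqref{EqTransfer}, the square $x_n+r_nR$ and the vector $t_nb_R$ have the required properties for $n$ large, a contradiction.
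\end{proof}

We now iterate Lemma \ref{LemStep}. Given a square $Q_0$, pick a uniform random point in it. Let $Q_n$ be the descendant of generation $n$ that contains this point, and $r_n$ its side. In this section and the next one, expectations and stopping times refer to the process $(Q_n)$.

\begin{lemma}\label{LemDescent}
There exists $C_1\ge1$ with the following property. Let $r_0\le1/(8A)$ and $p_0\in\R^2$. Let $\sigma$ be a bounded stopping time such that, for each $n<\sigma$, either $D(Q_n)\ge3Tk$ or $kr_n\le1$. Then there exist vectors $p_n$ depending only on $Q_n$, for $n\le\sigma$, such that
\begin{equation*}
\E\Big[\max_{n\le\sigma}\big(D(Q_n,p_n)+|p_n-p_0|\big)\Big]\le C_1\Big(D(Q_0,p_0)+r_0|p_0|+\E\big[r_\sigma^{-1}\big]\Big).
\end{equation*}
In particular,
\begin{equation}\label{EqDescent}
\E\Big[\max_{n\le\sigma}D(Q_n)\Big]\le3C_1\Big(D(Q_0)+\E\big[r_\sigma^{-1}\big]\Big).
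\end{equation}
\end{lemma}

\begin{proof}
Given $p_n$, set $d_n=D(Q_n,p_n)$ and $\gamma_n=d_n+T/r_n+r_n|p_n|$. If $n<\sigma$, the assumption and \eqref{EqTilt} give $|p_n|+\gamma_n\ge Tk$. Lemma \ref{LemStep} then defines $p_{n+1}$ with
\begin{equation*}
|p_{n+1}-p_n|\le A\gamma_n,\qquad\E[d_{n+1}\mid Q_n]\le\frac{\gamma_n}2.
\end{equation*}
The quantity $\Sigma=\E\sum_{n<\sigma}\gamma_n$ is finite, and
\begin{equation*}
\E\sum_{n\le\sigma}d_n\le d_0+\frac\Sigma2,\qquad\E\max_{n\le\sigma}|p_n-p_0|\le A\Sigma.
\end{equation*}
Since $\sum_{n<\sigma}r_n^{-1}\le r_\sigma^{-1}$ and $\sum_nr_n\le2r_0$, we get
\begin{equation*}
\Sigma\le d_0+\frac\Sigma2+T\,\E\big[r_\sigma^{-1}\big]+2r_0\big(|p_0|+A\Sigma\big).
\end{equation*}
As $2r_0A\le\frac14$, this bounds $\Sigma$ and proves the first estimate. The second one follows from \eqref{EqTilt} with the choice $p_0=0$.
\end{proof}

We fix $\beta=(24C_1T^2)^{-1}$ and $\overline r=\min(\beta,1/(8A))$. Let $Q_*$ be a square of side $\overline r$ and assume that $k\overline r$ is a nonnegative integer power of $m$. The descendants of $Q_*$ of side $1/k$ are called \emph{cells}. The following bound is the main estimate of the paper. Its last step is a stopping time argument of John--Nirenberg type.

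\begin{proposition}\label{PropMean}
We have
\begin{equation*}
\sum_{Q\ \mathrm{cell}}|Q|\,D(Q)\le C|Q_*|\big(D(Q_*)+k\big).
\end{equation*}
\end{proposition}

\begin{proof}
In this proof, a \emph{grid square} is $Q_*$ or one of its descendants of side at least $1/k$. We call it \emph{low} if $D(Q)\le3Tk$. For a grid square $Q$, let $Q^\flat$ be the union of the low squares contained in $Q$. Let $f$ be the function equal to $D(Q)$ on each cell $Q$. Let $\Theta$ be the largest mean of $f$ over a low square, with $\Theta=0$ if there is none.

\medskip\noindent
\textbf{Step 1.} Start the process from a grid square $Q$ and stop it at the first square that is low or is a cell. This stopping time $\sigma$ satisfies the assumption of Lemma \ref{LemDescent}, and $r_\sigma^{-1}\le k$. The low stopping squares form a partition of $Q^\flat$ and the other ones are cells. Hence \eqref{EqDescent} gives
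\begin{equation}\label{EqExcursion}
\int_Qf\le3C_1\big(D(Q)+k\big)|Q|+\Theta|Q^\flat|.
\end{equation}
Taking $Q=Q_*$, we see that it is enough to prove $\Theta\le Ck$.

\medskip\noindent
\textbf{Step 2.} We claim that for every grid square $R$ and $p\in\R^2$,
\begin{equation}\label{EqPersist}
|p|\ge k/\beta\quad\text{and}\quad D(R,p)\le\beta|p|\qquad\Longrightarrow\qquad|R^\flat|\le\tfrac12|R|.
\end{equation}
Apply Lemma \ref{LemDescent} from $R$ with $p_0=p$ and the same stopping rule. Its right-hand side is at most $3C_1\beta|p|\le|p|/(8T)$. With probability at least $\frac12$, we therefore have
\begin{equation*}
D(Q_\sigma,p_\sigma)+|p_\sigma-p|\le\frac{|p|}{4T}.
\end{equation*}
On this event $|p_\sigma|\ge\frac34|p|\ge2Tk\ge T(k+1/r_\sigma)$, and Lemma \ref{LemStep}(ii) gives
\begin{equation*}
D(Q_\sigma)\ge\frac{3|p|}{4T}-\frac{|p|}{4T}\ge12Tk.
\end{equation*}
So $Q_\sigma$ is not low, which proves \eqref{EqPersist}.

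\medskip\noindent
\textbf{Step 3.} Let $J$ be given by Lemma \ref{LemSlope} and set
\begin{equation*}
t=\max(3C_0T,J/\beta)\,k,\qquad t'=C_0^{J+1}t.
\end{equation*}
Fix a low square $Q_0$ and count generations from it, the cells being of generation $n_*$. Write $Q_n(x)$ for the square of generation $n$ that contains $x$. Let $\mathcal G$ be the set of points $x\in Q_0$ for which there is no pair $i<j\le n_*$ with $D(Q_i(x))>t'$ and $Q_j(x)$ low. We claim that
\begin{equation}\label{EqGood}
|\mathcal G|\ge c|Q_0|
\end{equation}
for a constant $c>0$. By the weak type inequality for the maximal function, it is enough to find for each $x\in\frac12Q_0$ an integer $n$ such that
\begin{equation}\label{EqDensity}
|\mathcal G\cap7Q_n(x)|\ge\tfrac12m^{-2J}|Q_n(x)|.
\end{equation}

Since $m\ge10$, we have $3Q_1(x)\subset Q_0$ and $7Q_n(x)\subset3Q_{n-1}(x)$. Let $n$ be the first integer in $[1,n_*]$ such that $3Q_n(x)$ contains a square $Q$ of generation $n$ with $D(Q)>t$. If there is no such integer, the cell of $x$ is contained in $\mathcal G$ and \eqref{EqDensity} holds with $n_*$. Otherwise $n\ge2$, because the children of $Q_0$ have growth rate at most $t$ by \eqref{EqJump}.

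We have $5Q\subset7Q_n(x)\subset3Q_i(x)$ for $1\le i<n$. By the minimality of $n$, each square $Q'\subset5Q$ of generation $n$ has the property that all its strict ancestors in $Q_0$ have growth rate at most $t$. By \eqref{EqJump}, $D(Q')\le C_0t$, and the grid squares at most $J$ generations below $Q'$ have growth rate at most $t'$. If $n+J\ge n_*$, this shows that $5Q\subset\mathcal G$ and \eqref{EqDensity} holds.

If $n+J<n_*$, we apply Lemma \ref{LemSlope}, which is possible since $t\ge2Jk$. It gives a grid square $R\subset5Q$ of generation at most $n+J$ and a vector $p$ with $|p|\ge t/J\ge k/\beta$ and $D(R,p)\le\beta|p|$. The ancestors of $R$ in $Q_0$ have growth rate at most $t'$, and a point of $R\setminus R^\flat$ belongs to no low square contained in $R$. Hence $R\setminus R^\flat\subset\mathcal G$, and \eqref{EqDensity} follows from \eqref{EqPersist}.

\medskip\noindent
\textbf{Step 4.} Consider the maximal grid squares $Q\subset Q_0$ with $D(Q)>t'$. They satisfy $D(Q)\le C_0t'$ by \eqref{EqJump}, and $f\le t'$ outside of them. The corresponding sets $Q^\flat$ are pairwise disjoint and do not meet $\mathcal G$. Summing \eqref{EqExcursion} over these squares and using \eqref{EqGood}, we get
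\begin{equation*}
\int_{Q_0}f\le Ck|Q_0|+(1-c)\Theta|Q_0|.
\end{equation*}
This holds for every low square $Q_0$, so $\Theta\le Ck+(1-c)\Theta$. There are finitely many grid squares, hence $\Theta$ is finite and $\Theta\le Ck/c$.
\end{proof}

\section{Nodal length in a cell}\label{SecCell}

We first treat a very small square with bounded growth. The proof follows the compactness method of \cite{HHL,HS}, with a propagation of the doubling condition in the spirit of \cite{LS}.

\begin{lemma}\label{LemTame}
For every $N>0$, there exist $\eta\in(0,1)$ and $C_N>0$ such that $\SH^1(\CZ(v)\cap Q)\le C_Nr$ for every square $Q$ of side $r$ with $rD(Q)\le N$ and $kr\le\eta$.
\end{lemma}

\begin{proof}
Rescale $Q$ to $\sq$. Since $r\le kr\le\eta$, the equation on $3\sq$ takes the form
\begin{equation*}
\nabla\cdot(a\nabla v)+bv=0,\qquad\|a-1\|_{\CC^\alpha}+\|b\|_{L^\infty}\le C\eta^\alpha,
\end{equation*}
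and this is preserved when a smaller disc is rescaled to unit size. By the interior $\CC^{1,\alpha}$ estimate, a sequence of such functions that is bounded in $L^2$, with $\eta\to0$, has a subsequence that converges in $\CC^1_{\mathrm{loc}}$ to a harmonic function. Let $I(x,\rho)$ be the mean of $v^2$ over $B(x,\rho)$. We claim that there exists $\ell\in\mathbb N+\frac12$ such that, for $\eta$ small,
\begin{equation}\label{EqDoubling}
I(x,2\rho)\le4^\ell I(x,\rho)\qquad\text{for all }x\in\overline\sq\text{ and }\rho=2^{-j},\ j\ge2.
\end{equation}

Normalize $\|v\|_{L^2(\sq)}=1$, so that $\|v\|_{L^2(3\sq)}\le e^N$. A harmonic limit of such functions is nonzero, hence it vanishes on no disc. So $I(x,\frac14)$ is bounded from below for $\eta$ small, which gives $\ell$ and the case $j=2$. Suppose that \eqref{EqDoubling} holds for some $\rho$ and fails for $\rho/2$, along a sequence with $\eta\to0$. After rescaling, we obtain a harmonic function on $B(0,2)$ whose means satisfy $I(1)=1$, $I(2)\le4^\ell$ and $I(\frac12)\le4^{-\ell}$. These means have the form $I(\rho)=\sum_ic_i\rho^{2i}$ with $c_i\ge0$. Thus $\sum_ic_i=1$ and
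\begin{equation*}
\sum_ic_i\big(4^{i-\ell}+4^{\ell-i}\big)\le2.
\end{equation*}
This is impossible since $|i-\ell|\ge\frac12$, and \eqref{EqDoubling} follows by induction.

Next, for $\eta$ small and $x,\rho$ as in \eqref{EqDoubling}, the set $\CZ(v)\cap B(x,\rho)$ is covered by a set of length at most $C\rho$ and by finitely many discs whose radii sum to at most $\rho/8$. Otherwise, take counterexamples with $C\to\infty$ and $\eta\to0$. After rescaling and normalization, they converge to a nonzero harmonic function $h$ on $B(0,2)$. The common zeros of $h$ and $\nabla h$ in $\overline{B(0,1)}$ are finitely many, and we cover them by open discs with total radius at most $\frac18$. The rest of $\overline{B(0,1)}$ is covered by finitely many squares, on each of which one of $h,\partial_1h,\partial_2h$ is bounded away from zero. By the convergence in $\CC^1$, the nodal sets in these squares are eventually contained in graphs with bounded Lipschitz constants. This is a contradiction.

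We discard the small discs that do not meet $\overline\sq$. Each of the other ones is contained in a disc centered in $\overline\sq$ with a dyadic radius at most four times larger. The new radii sum to at most $\rho/2$, so we can iterate. The lengths produced at the successive steps sum to at most $2C\rho$. The remaining set is covered, for every $j$, by discs with total radius at most $2^{-j}\rho$, hence it has zero length. It remains to cover $\overline\sq$ by a fixed number of discs of radius $\frac14$.
\end{proof}

For smooth coefficients, a bound like the following one is due to Roy-Fortin \cite{RF}. Here it comes from Lemma \ref{LemDescent}.

\begin{proposition}\label{PropCell}
Every square $Q_0$ of side $1/k\le\overline r$ satisfies
\begin{equation*}
\SH^1\big(\CZ(v)\cap Q_0\big)\le C|Q_0|\big(D(Q_0)+k\big).
\end{equation*}
\end{proposition}

\begin{proof}
Let $N=6mC_1$ and let $\eta$ be given by Lemma \ref{LemTame}. Let $\sigma_\infty\in[1,\infty]$ be the first $n$ such that $r_nD(Q_n)\le N$ and $kr_n\le\eta$. For $j\ge1$, the stopping time $\sigma=\min(\sigma_\infty,j)$ satisfies the assumption of Lemma \ref{LemDescent}. One of the two conditions fails at time $\sigma-1$, hence
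\begin{equation*}
\frac1{r_\sigma}=\frac m{r_{\sigma-1}}\le\frac mND(Q_{\sigma-1})+\frac{mk}\eta.
\end{equation*}
Taking expectations and using \eqref{EqDescent}, we get $\E[r_\sigma^{-1}]\le D(Q_0)+2mk/\eta$. The sum of the sides of the stopping squares equals $|Q_0|\,\E[r_\sigma^{-1}]$, so it is at most
\begin{equation*}
L=|Q_0|\big(D(Q_0)+2mk/\eta\big)
\end{equation*}
for every $j$. By Lemma \ref{LemTame}, the part of the nodal set where $\sigma_\infty<\infty$ has length at most $C_NL$. The set where $\sigma_\infty=\infty$ is covered, for every $j$, by squares of generation $j$ with total side at most $L$. Its length is therefore at most $\sqrt2L$.
\end{proof}

\section{Nodal length on the surface}\label{SecSurface}

We come back to the smooth closed connected surface $M$. The first theorem is deterministic.

\begin{theorem}\label{ThmWeighted}
Let $\alpha\in(\frac12,1)$ and $\|X\|_{\CC^\alpha(M)}\le\Lambda_0$. There exists $C=C(M,\alpha,\Lambda_0)$ such that every nonzero real weak solution $v\in H^1(M)$ of
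\begin{equation*}
-\nabla\cdot(e^{2X}\nabla v)=\lambda e^{2X}v
\end{equation*}
satisfies
\begin{equation*}
C^{-1}\sqrt\lambda\le\SH^1\big(\CZ(v)\big)\le C\sqrt\lambda.
\end{equation*}
\end{theorem}

\begin{proof}
If $\lambda=0$, then $v$ is constant. Otherwise the min-max principle gives $\lambda\ge c>0$. Choose finitely many isothermal charts, each defined on a neighborhood of $\overline\CU$, such that the images of the square $Q_*=\overline r\,\sq$ cover $M$. Let $k$ be the smallest number of the form $m^j/\overline r$, with $j\ge0$ an integer, such that $k\ge\sqrt\lambda$. Then $k\le C\sqrt\lambda$. In a chart where the metric is $g_0(x)|\mathrm dx|^2$, the function $v$ solves \eqref{EqLocal} with $q=\lambda g_0/k^2$ and with $\Lambda$ depending only on $M,\alpha$ and $\Lambda_0$. Lengths and areas in the charts are comparable to those on $M$.

The order of these choices is harmless, although $\overline r$ depends on $\Lambda$. One first fixes charts defined on a neighborhood of $[-6,6]^2$ such that the images of $\sq$ cover $M$. This determines $\Lambda$ and $\overline r$, and one then takes finitely many translates of these charts.

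\medskip\noindent
\textbf{Growth at unit scale.} We claim that for every nonempty open set $O\subset M$,
\begin{equation}\label{EqDF}
\|v\|_{L^2(M)}\le e^{C_Ok}\|v\|_{L^2(O)},
\end{equation}
which extends a bound of \cite{DF88}. By the end of Section \ref{SecCarleman} and the connectedness of $M$, the function $v$ vanishes on no open set. If \eqref{EqDF} fails, there are weights and solutions with $\|v_n\|_{L^2(M)}=1$ and $\|v_n\|_{L^2(O)}\le e^{-nk_n}$. Apply Proposition \ref{PropSub} in every chart, along a common subsequence, with $g_n=v_n$, $x_n=p_n=0$, $r_n=1$ and $\gamma_n=nk_n$. By \eqref{EqProfile}, the profiles agree on the overlaps. They define an upper semicontinuous function $s\le0$ on $M$ that is subharmonic in each chart. The normalization and the compactness of $M$ give $\max_Ms=0$, hence $s\equiv0$ by the maximum principle. This contradicts the bound $s\le-1$ on $O$.

\medskip\noindent
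\textbf{Upper bound.} By \eqref{EqDF}, we have $D(Q_*)\le Ck$ in each chart. Propositions \ref{PropCell} and \ref{PropMean} give
\begin{equation*}
\SH^1\big(\CZ(v)\cap Q_*\big)\le C\sum_{Q\ \mathrm{cell}}|Q|\big(D(Q)+k\big)\le Ck,
\end{equation*}
and we sum over the charts.

\medskip\noindent
\textbf{Lower bound.} This is the classical argument of \cite{Bruning}, which only needs $X$ to be bounded. We work in the charts. If $v$ has no zero in a disc $B$, testing the equation against $\phi^2/v$ gives
\begin{equation*}
\lambda\int_Bg_0e^{2X}\phi^2\le\int_Be^{2X}|\nabla\phi|^2\qquad\text{for all }\phi\in\CC_c^\infty(B),
\end{equation*}
so the radius of $B$ is at most $C/\sqrt\lambda$. Moreover $v$ has at least one zero, since $\int_Me^{2X}v=0$. For a small constant $c>0$, we can therefore find at least $c\lambda$ disjoint discs of radius $c/\sqrt\lambda$ centered at zeros of $v$.

Let $x$ be one of the centers and $B=B(x,\rho)$ with $\rho<c/\sqrt\lambda$. Suppose that $v$ has no zero on $\partial B$, say $v>0$ there. Testing the equation against $\min(v,0)\mathbf 1_B$ and using the Poincaré inequality, we get $v\ge0$ in $B$ if $c$ is small enough. Then $-\nabla\cdot(e^{2X}\nabla v)\ge0$ in $B$, and the weak maximum principle gives $v(x)\ge\min_{\partial B}v>0$, which is false. So $\CZ(v)$ meets all these circles. As the distance to $x$ is $1$-Lipschitz, each of the discs contains a length at least $c/\sqrt\lambda$ of the nodal set. Summing over the discs completes the proof.
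\end{proof}

\begin{theorem}\label{ThmAnderson}
Let $H$ be the Anderson Hamiltonian with white noise potential on $M$, with eigenvalues $\lambda_0<\lambda_1\le\lambda_2\le\dots$ Almost surely, there exists a finite constant $C$ such that for every $n\ge0$ and every real eigenfunction $u$ with eigenvalue $\lambda_n$,
\begin{equation*}
C^{-1}\sqrt{\lambda_n-\lambda_0}\le\SH^1\big(\CZ(u)\big)\le C\sqrt{\lambda_n-\lambda_0}
\end{equation*}
and
\begin{equation*}
C^{-1}\sqrt n\le\SH^1\big(\CZ(u)\big)\le C\sqrt n.
\end{equation*}
\end{theorem}

\begin{proof}
Let $X\in\CC^{3/4}(M)$ be given by Proposition \ref{PropGround}. The function $v=e^{-X}u$ has the same zeros as $u$, and Theorem \ref{ThmWeighted} applies to it with $\lambda=\lambda_n-\lambda_0$. This gives the first estimate. By the min-max principle, $\lambda_n-\lambda_0$ differs from the $n$-th eigenvalue of $-\Delta$ by a factor at most $e^{4\|X\|_{L^\infty}}$. The second estimate then follows from Weyl's law for the Laplacian.
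\end{proof}

\begin{remark}
The noise only enters through the form \eqref{EqForm}. The conclusion therefore holds for any operator defined by such a form with $Y,U\in\CC^\alpha$ and $\alpha>\frac12$. This includes every deterministic potential in $\CC^{-1+\kappa}(M)$ with $\kappa>0$, for which no renormalization is needed. The condition $\alpha>\frac12$ is only used in \eqref{EqHalf}, and we do not know whether it is necessary. The proof does not cover the three-dimensional operator, since Lemma \ref{LemCarleman} uses that the orthogonal complement of $\nabla\psi$ is a line.
\end{remark}

\end{document}
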